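\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Super-Brownian motion with interactive branching]{Regularity of noisy observations and uniqueness for super-Brownian motion with interactive branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a super-Brownian motion $X$ in $\R^d$ whose branching rate $\gamma(X_t,x)$ depends on the position $x$ and on the whole population $X_t$. We prove that its martingale problem is well posed, in every dimension, for initial measures with finite moments. The rate is assumed to be bounded above and away from zero, uniformly continuous in $x$, and $\alpha$-H\"older in the population for a smooth Wasserstein distance, with $\alpha>2/3$. The interaction need not be small. This answers the uniqueness question for interactive branching when individuals interact through smooth kernels. In the proof, the population is observed through a Poisson sample and a more accurate Gaussian measurement. A Hermite weight estimate then shows that the interaction creates less information than the branching destroys.
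\end{abstract}

\maketitle

\noindent{\small {\bf Keywords.} Superprocesses; interactive branching; martingale problem; Hermite polynomials.

\noindent{\bf AMS subject classification.} 60J68, 60G57, 60G35.}

\section{Introduction}

\subsection{Hermite weights and regularity}

The Hessian of a Gaussian average is an average against a Hermite polynomial. That polynomial is centered, so a constant can be subtracted from the integrand. If $G$ is a standard Gaussian vector and $h$ is $\alpha$-H\"older, this gives
\begin{equation}\label{eq:gms}
\partial_{ij}\E h(x+\lambda^{-1/2}G)=\lambda\,\E\big[(G_iG_j-\delta_{ij})\big(h(x+\lambda^{-1/2}G)-h(x)\big)\big]=\mathcal O(\lambda^{1-\alpha/2}).
\end{equation}
Gallou\"et, Mijoule and Swan \cite{GMS} combine the gain $\lambda^{-\alpha/2}$ with a splitting of the integral over scales that defines Barbour's solution of the Stein equation. They find that the Hessian of this solution is $\alpha$-H\"older up to a logarithm, and deduce rates in the multivariate central limit theorem.

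A similar gain, followed by an integration over scales, appears below for a diffusion in a space of measures. The H\"older function will be the diffusion coefficient.

\subsection{Interactive branching}

Let $\cM$ be the space of finite measures on $\R^d$ with the weak topology. Write $\mu(\varphi)=\int\varphi\,d\mu$ and $|\mu|=\mu(1)$. Given $\gamma:\cM\times\R^d\to(0,\infty)$, a \emph{solution} is a continuous adapted $\cM$-valued process $X$ such that, for every $\varphi\in C_b^2(\R^d)$,
\begin{equation}\label{eq:MP}
\begin{gathered}
X_t(\varphi)-X_0(\varphi)-\frac12\int_0^tX_u(\Delta\varphi)\,du\quad\text{is a continuous local martingale}\\
\text{with bracket}\quad\int_0^tX_u\big(\gamma(X_u,\cdot)\varphi^2\big)\,du.
\end{gathered}
\end{equation}
Solutions arise as limit points of systems of critical branching particles in which a particle at $x$ branches at a rate proportional to $\gamma(X_t,x)$, see \cite{MR}. The basic example is $\gamma(\mu,x)=g(p*\mu(x))$, where the rate responds to local crowding.

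If $\gamma$ does not depend on $\mu$, the solution is unique in law by the log-Laplace duality. Interaction destroys this duality. Interactive growth rates can still be treated by Dawson's Girsanov theorem \cite{Daw}, and interactive motions by the historical calculus of Perkins \cite{Per95} or the particle representation of Donnelly and Kurtz \cite{DK}. Uniqueness for interactive branching rates has been a long-standing open problem, even for smooth $\gamma$; see \cite[Chapter V]{Per02} and \cite{ABBP}.

Several special cases are known. Dawson and March \cite{DM} treat Fleming--Viot processes whose sampling rate is a small and very smooth perturbation of a constant. When $\R^d$ is replaced by a finite set, \eqref{eq:MP} becomes a degenerate stochastic differential equation, for which uniqueness is due to Athreya, Barlow, Bass and Perkins \cite{ABBP} and to Bass and Perkins \cite{BP03}; countable sets are considered in \cite{BP04}. For $d=1$, certain rates can be handled through an equation for the distribution function of $X_t$ \cite{MX,JXY}. Very recently, Li, Xiong and Yang \cite{LXY} used a comparison principle to obtain well-posedness for $d=1$ and rates that depend on the density of $X_t$ at $x$. For one-dimensional heat equations with nondegenerate noise, Han \cite{Han} proved uniqueness in law for every H\"older exponent. These last results concern function-valued solutions, whereas super-Brownian motion is singular when $d\geq2$.

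\subsection{Contribution}

We measure the dependence on the population with the smooth Wasserstein distance
$$\cW(\mu,\nu)=\sup\big\{|\mu(\varphi)-\nu(\varphi)|\;:\;\|\partial^\beta\varphi\|_\infty\leq1\text{ for all }|\beta|\leq d+4\big\}.$$
Our assumptions are the following.
\begin{itemize}
\item[(H1)] There are constants such that $0<\gamma_-\leq\gamma\leq\gamma_+<\infty$.
\item[(H2)] For some $\alpha\in(2/3,1]$ and $L<\infty$, $|\gamma(\mu,x)-\gamma(\nu,x)|\leq L\,\cW(\mu,\nu)^\alpha$ for all $\mu,\nu,x$.
\item[(H3)] For each $K$, the functions $\gamma(\mu,\cdot)$ with $|\mu|\leq K$ are uniformly equicontinuous.
\end{itemize}
Put $\la x\ra=(1+|x|^2)^{1/2}$. We call a random measure $X$, or its law, \emph{light-tailed} if $\E[X(\la\cdot\ra^p)^p]<\infty$ for all $p\geq1$. Any deterministic finite measure with compact support is light-tailed.

\begin{thm}\label{thm:main}
Let $d\geq1$ and assume {\rm(H1)--(H3)}. For every light-tailed initial law, \eqref{eq:MP} has a solution, and any two solutions have the same law on $C([0,\infty),\cM)$.
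\end{thm}

The hypotheses are immediate for interactions through a kernel.

\begin{cor}\label{cor:main}
Let $p:\R^d\times\R^d\to\R^k$ be uniformly continuous, with bounded derivatives of orders $0,\dots,d+4$ in its second variable. Let $g:\R^d\times\R^k\to[\gamma_-,\gamma_+]$ be uniformly continuous, and $\alpha$-H\"older in its second variable, uniformly in the first, with $\alpha\in(2/3,1]$. Then the conclusion of Theorem \ref{thm:main} holds for
$$\gamma(\mu,x)=g\Big(x,\int p(x,y)\,\mu(dy)\Big).$$
\end{cor}

This covers $g(p*\mu(x))$ and $g(x,\mu(\varphi_1),\dots,\mu(\varphi_k))$. To our knowledge, uniqueness was not known for either class when $d\geq2$, even for smooth $g$. In contrast with \cite{DM}, there is no smallness condition and $\gamma$ need not be differentiable. We do not claim that $2/3$ and $d+4$ are optimal. In particular, we do not cover all rates that are Lipschitz for the bounded Lipschitz distance, nor the pointwise interactions of \cite{LXY}.

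For the proof, we toss a coin to select one of two solutions, and show that noisy observations of $X_t$ say nothing about the coin. This draws on several known ideas. Regularizing a forward equation and bounding a commutator is the method of DiPerna and Lions \cite{DL}, applied to diffusions in \cite{Fig}. Comparing two laws through their density ratio is the approach of \cite{BRS}, and Lacker \cite{Lac} uses a hierarchy of entropy inequalities indexed by the size of a sample. That a Poisson sample of a superprocess evolves as a branching particle system underlies \cite{KR}. The new point is to use two observations with different accuracies. The accurate one freezes the branching rate, and the coarse one provides dissipation for both.

\section{Regularity of noisy observations}\label{sec:reg}

In Sections \ref{sec:reg}, \ref{sec:uniq} and \ref{sec:proofs} we assume (H1), (H2) and
\begin{itemize}
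\item[(H3$'$)] the functions $\gamma(\mu,\cdot)$, $\mu\in\cM$, are uniformly equicontinuous.
\end{itemize}
Fix a smooth, compactly supported probability density $\chi$ such that
\begin{equation}\label{eq:moll}
\|\gamma(\mu,\cdot)-\chi*\gamma(\mu,\cdot)\|_\infty\leq\gamma_-/8\qquad\text{for all }\mu.
\end{equation}
Let $s=\lfloor d/2\rfloor+3$ and $r\in(0,1]$. We denote by $\cH$ the completion of $C_c^\infty(\R^d)$ for the Hilbert norm
$$\|\varphi\|^2=\sum_{|\beta|\leq s}r^{2|\beta|}\int|\partial^\beta\varphi(x)|^2\la x\ra^{-2d-2}dx,$$
and by $(\cdot,\cdot)$ its scalar product. Sobolev's inequality on unit balls gives
\begin{equation}\label{eq:sob}
|\partial^\beta\varphi(z)|\leq C\la z\ra^{d+1}\|\varphi\|,\qquad|\beta|\leq2.
\end{equation}
Hence there are $k_z\in\cH$ with $\varphi(z)=(k_z,\varphi)$ and $\|k_z\|\leq C\la z\ra^{d+1}$. We put $k_\mu=\int k_z\,\mu(dz)$ when this integral converges. Let $W$ be an isonormal Gaussian process on $\cH$. By truncation and separability, the supremum defining $\cW$ can be restricted to a countable set $\mathcal C\subset C_c^\infty(\R^d)$. The next two facts are checked in Section \ref{sec:proofs}.

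\begin{prop}\label{prop:H}
One can fix $r$ so that, for every measurable $g:\R^d\to[\gamma_-,\gamma_+]$,
\begin{equation}\label{eq:garding}
(\varphi,(\chi*g)\varphi)\geq\frac{\gamma_-}2\|\varphi\|^2,\qquad\varphi\in\cH.
\end{equation}
Moreover, $z\mapsto W(k_z)$ has a continuous version, and all moments of
$$Z_W=\sup_{\varphi\in\mathcal C}|W(\varphi)|+\sup_z\la z\ra^{-2d-2}|W(k_z)|$$
are finite.
\end{prop}

Since $\alpha>2/3$, we can fix $q$ with
\begin{equation}\label{eq:q}
1/\alpha<q<3/2.
\end{equation}
Let $\sigma$ be a random sign and $X$ a light-tailed random measure, with any joint law. Let $N\geq1$ be real and $\lambda=N^q$. Given $(\sigma,X)$, let $\eta$ be a Poisson process with intensity $NX$, and take $W$ independent of $(\sigma,X,\eta)$. The \emph{observation at level $N$} is $\omega=(\eta,\zeta)$, where
$$\zeta(\varphi)=X(\varphi)+\lambda^{-1/2}W(\varphi),\qquad\varphi\in\cH.$$
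We identify $\zeta$ with the sequence of its values on an orthonormal basis contained in $C_c^\infty$, and write $\omega\pm\delta_z=(\eta\pm\delta_z,\zeta)$. Mecke's formula \cite[Theorem 4.1]{LP} states that, for nonnegative or integrable $F$,
\begin{equation}\label{eq:mecke}
\E\sum_{z\in\eta}F(\sigma,X,\omega-\delta_z,z)=N\,\E\int F(\sigma,X,\omega,z)\,X(dz).
\end{equation}

Define
\begin{gather*}
\rho=\E[\sigma|X],\qquad f(\omega)=\E[\sigma|\omega]=\E[\rho|\omega],\qquad\xi=\rho-f,\\
U_N=\E f^2,\qquad U_\infty=\E\rho^2,\qquad R_N=\E\xi^2=U_\infty-U_N.
\end{gather*}
Thus $U_N$ measures what $\omega$ reveals about $\sigma$. Note that $\E[\xi|\omega]=0$, and that $\sigma$ can be replaced by $\rho$ in any expectation where it multiplies a function of $(X,\eta,W)$. We freeze the rate using $\zeta$ alone:
$$\hat\gamma(z)=\E[\gamma(X,z)|\zeta],\qquad\Gamma=\sup_z|\gamma(X,z)-\hat\gamma(z)|.$$
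Finally, let $\bar\xi=(\xi^2+\E[\xi^2|\omega])^{1/2}$ and $D_zf=f(\omega+\delta_z)-f(\omega)$. For $g\in\cH$, let $\partial_g$ be the derivative at $\tau=0$ along the shift $\zeta\mapsto\zeta+\tau(g,\cdot)$.

Unless stated otherwise, constants depend only on $d$, $\gamma$, $q$ and upper bounds for the moments $\E[X(\la\cdot\ra^p)^p]$. The letter $Z$ stands for a nonnegative random variable, changing from line to line, each of whose moments is bounded by such a constant. Examples are $X(\la\cdot\ra^p)$, $|\eta|/N$, $Z_W$, and their products and conditional expectations.

\begin{prop}\label{prop:deriv}
Let $y(z)=X(k_z)-\E[X(k_z)|\omega]$, and set
$$\psi=\lambda\,\E[\xi k_X|\omega]\in\cH,\qquad H(z)=\lambda^2\,\E[\xi\,y(z)^2|\omega].$$
Then a version of $f$ satisfies $\partial_gf=(\psi,g)$ and $\partial^2_{k_z}f=H(z)$. We have
\begin{equation}\label{eq:bounds}
|H(z)|\leq\lambda\,Z\,\bar\xi\,\la z\ra^{4d+4},\qquad\Gamma\leq\lambda^{-\alpha/2}Z.
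\end{equation}
If $h=h(\omega,z)$ is measurable and $\E X(|h|)<\infty$, then
\begin{equation}\label{eq:ibpP}
\E[\xi X(h)]=\E X(h\,Df).
\end{equation}
If $h=h(\omega)$ is a square integrable random element of $\cH$, then
\begin{equation}\label{eq:ibpG}
\E[\xi X(h)]=\lambda^{-1}\E(\psi,h).
\end{equation}
\end{prop}

\begin{proof}
By the formulas of Cameron--Martin and Bayes, the law of $X$ given $\omega$ has a density proportional to
$$\mu\mapsto\exp\big(\lambda\zeta(k_\mu)-\lambda\|k_\mu\|^2/2\big)$$
with respect to the law of $X$ given $\eta$. We use the corresponding version of $f$. Shifting $\zeta$ by $\tau g$ multiplies this density by $\exp(\lambda\tau\mu(g))$. The shift preserves null sets, so the normalizing constant is almost surely finite for all integers $\tau$, hence for all real $\tau$. Thus $f$ is smooth along the shift. Its first two derivatives are $\lambda\Cov(\rho,X(g)|\omega)$ and $\lambda^2$ times the conditional third cumulant of $(\rho,X(g),X(g))$, as claimed.

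Since $\zeta(k_z)$ is a function of $\omega$,
$$y(z)=-\lambda^{-1/2}\big(W(k_z)-\E[W(k_z)|\omega]\big).$$
So $|y(z)|\leq\lambda^{-1/2}Z\la z\ra^{2d+2}$, and the bound on $H$ follows from the Cauchy--Schwarz inequality. Next, let $(X',W')$ be a conditionally independent copy of $(X,W)$ given $\zeta$. Then $X(\varphi)-X'(\varphi)=\lambda^{-1/2}(W'(\varphi)-W(\varphi))$ for $\varphi\in\mathcal C$. By (H2),
$$\Gamma\leq L\lambda^{-\alpha/2}\,\E[(Z_W+Z_{W'})^\alpha|X,W].$$

To prove \eqref{eq:ibpP}, observe that by \eqref{eq:mecke}
$$N\,\E\int h(\omega,z)\big(\rho-f(\omega+\delta_z)\big)X(dz)=\E\Big[\xi\sum_{z\in\eta}h(\omega-\delta_z,z)\Big]=0,$$
and that $\rho-f(\omega+\delta_z)=\xi-D_zf$. Identity \eqref{eq:ibpG} follows from the definition of $\psi$.
\end{proof}

Each part of the observation has an energy:
$$\cE_1=N^2\,\E X\big((Df)^2\big),\qquad\cE_2=\frac N\lambda\,\E\|\psi\|^2.$$
Both are finite, and together they control the gain of information from one level to the next.

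\begin{prop}\label{prop:scale}
The function $N\mapsto U_N$ is nondecreasing, locally Lipschitz, and tends to $U_\infty$. Its upper right derivative satisfies $N^2U_N'\leq\cE_1+q\,\cE_2$ for every $N\geq1$.
\end{prop}

We now introduce the functional that will describe the evolution of the observation. Write $\gamma(z)=\gamma(X,z)$, and define $a,b\in\cH$ by
$$a=\int\gamma(z)k_z\,(\eta-NX)(dz),\qquad(b,\varphi)=\frac12X(\Delta\varphi).$$
By \eqref{eq:sob}, $\|b\|\leq Z$. Consider the Hermite weight
$$w=\frac\lambda2\int\gamma(z)\big(W(k_z)^2-\|k_z\|^2\big)X(dz)+\sqrt\lambda\,W(a)+\sqrt\lambda\,W(b).$$
For a bounded measurable function $\Phi$ of $(\sigma,\omega)$, with $\sigma$ omitted from the notation, let
\begin{align*}
\cB^0(\Phi)&=\E[w\,\Phi(\omega)]+\frac N2\,\E\sum_{z\in\eta}\gamma(z)\big(\Phi(\omega-\delta_z)-\Phi(\omega)\big),\\
\cB(\Phi)&=\cB^0(\Phi)+\frac N2\,\E\sum_{z\in\eta}\gamma(z)\big(\Phi(\omega+\delta_z)-\Phi(\omega)\big).
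\end{align*}
We shall see in Section \ref{sec:uniq} that, along a solution, $U_N$ grows at rate at most
\begin{equation}\label{eq:S}
S_N=\cB^0(2\sigma f-f^2)+\frac N{2\gamma_-}\,\E\big[|\eta|\,\Gamma^2\xi^2\big].
\end{equation}

Our main estimate bounds $S_N$, and its mechanism is as follows. The negative part of $S_N$ is of order $\cE_1+\cE_2$. After integration over $N$, it is worth $NR_N$. The second order Hermite weight produces the term $\E[\xi X(\gamma H)]$, which a priori has the larger order $\lambda R_N$. As in \eqref{eq:gms}, we subtract the frozen value $\hat\gamma$ and use H\"older continuity, which leaves $\lambda^{1-\alpha/2}R_N$. Because $\xi$ is centered, the subtracted term costs only $\lambda^2N^{-2}R_N$ and a small fraction of $\cE_1$. Lastly, the sample undergoes about $N^2$ births and deaths per unit time, at rates known up to $\lambda^{-\alpha/2}$. This costs $N^2\lambda^{-\alpha}R_N$. Condition \eqref{eq:q} makes all three factors $o(N)$.

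\begin{prop}\label{prop:main}
There are $\kappa>0$ and $C<\infty$ such that, for all $N\geq1$,
$$S_N\leq-\frac{\gamma_-}4(\cE_1+\cE_2)+CN^{1-\kappa}R_N+\frac CN.$$
\end{prop}

Propositions \ref{prop:scale} and \ref{prop:main} are proved in Section \ref{sec:proofs}.

\section{Uniqueness in the martingale problem}\label{sec:uniq}

A solution with light-tailed initial law satisfies
\begin{equation}\label{eq:mom}
\E\sup_{t\leq T}X_t(\la\cdot\ra^p)^n<\infty\qquad\text{for all }T,p,n.
\end{equation}
Indeed, the bounded function $\varphi=\la\cdot\ra^p(1+\epsilon\la\cdot\ra^2)^{-p/2}$ satisfies $|\Delta\varphi|\leq C\varphi$, uniformly in $\epsilon>0$. After localization, Gronwall's lemma gives $\E X_t(\varphi)\leq e^{Ct}\E X_0(\varphi)$. Together with the Burkholder--Davis--Gundy inequality, it also gives, for $n\geq2$,
$$\E\sup_{t\leq T}X_t(\varphi)^n\leq C\,\E X_0(\varphi)^n+C\int_0^T\E X_u(\varphi^2)^{n/2}du.$$
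Induction on $n=2,4,8,\dots$ and the limit $\epsilon\to0$ prove \eqref{eq:mom}.

Let $X^+$ and $X^-$ be two solutions with the same light-tailed initial law. Let $\sigma$ be an independent fair sign and $X=X^\sigma$. We apply Section \ref{sec:reg} to $(\sigma,X_t)$, and write $\omega_t$, $f_t$, $\cB_t$, $U_N(t)$, and so on. By \eqref{eq:mom}, the constants are uniform over $t\leq T$.

Let $Q_t$ be the Markov operator that moves the atoms of $\eta$ by independent Brownian motions for a time $t$, and leaves $\sigma$ and $\zeta$ unchanged.

\begin{prop}\label{prop:evol}
For $\Phi$ bounded and measurable and $t_0\leq t_1$,
$$\E\Phi(\omega_{t_1})=\E Q_{t_1-t_0}\Phi(\omega_{t_0})+\int_{t_0}^{t_1}\cB_u(Q_{t_1-u}\Phi)\,du.$$
\end{prop}

\begin{proof}
Both sides are integrals of $\Phi$ against finite signed measures. It is therefore enough to consider
$$\Phi=g(\sigma)\,e^{i\zeta(h)}\prod_{z\in\eta}(1-v(z)),\qquad h,v\in C_c^\infty,\quad0\leq v\leq1.$$
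Then $Q_{t_1-u}\Phi$ has the same form, with $v$ replaced by $v_u=e^{(t_1-u)\Delta/2}v$. Its conditional mean given $(\sigma,X_u)$ is
$$F_u=g(\sigma)\exp\big(X_u(ih-Nv_u)-\|h\|^2/(2\lambda)\big).$$
The martingale problem extends to smooth time-dependent test functions in the usual way. By It\^o's formula, the bounded process $F_u$ has drift
$$F_u\,X_u\Big(\frac i2\Delta h-\frac\gamma2h^2-iN\gamma v_uh+\frac{N^2}2\gamma v_u^2\Big).$$
We compare this with $\cB_u(Q_{t_1-u}\Phi)$. By Gaussian integration by parts, the weights $\sqrt\lambda W(k_z)$, $\lambda(W(k_z)^2-\|k_z\|^2)$ and $\sqrt\lambda W(b)$ act as the factors $ih(z)$, $-h(z)^2$ and $\frac i2X_u(\Delta h)$. By \eqref{eq:mecke}, the factor $i(\eta-NX_u)(\gamma h)$ then acts as $-iNX_u(\gamma v_uh)$. For the same reason, the two sums over $z\in\eta$ together act as $\frac{N^2}2X_u(\gamma v_u^2)$. So $\cB_u(Q_{t_1-u}\Phi)$ is the mean of the drift.
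\end{proof}

The next step needs no regularity of $f_t$ in time or in the positions of the atoms.

\begin{prop}\label{prop:growth}
Fix $N$. The function $t\mapsto U_N(t)$ is measurable. If $\bar S$ is integrable on $[0,T]$ and $S_N(u)\leq\bar S(u)$ for all $u$, then $U_N(t)\leq\int_0^t\bar S(u)\,du$ for $t\leq T$.
\end{prop}

\begin{proof}
In this proof constants may depend on $N$. Fix $t_0<t_1\leq T$. For $u\in[t_0,t_1]$, write
$$\Phi_u=Q_{t_1-u}(2\sigma f_{t_1}-f_{t_1}^2)=2\sigma g_u-g_u^2-v_u,\qquad g_u=Q_{t_1-u}f_{t_1}.$$
By Jensen's inequality, $0\leq v_u\leq1$. We have
$$\E\Phi_u(\omega_u)=U_N(u)-\delta(u),\qquad\delta(u)=\E\big[\big((g_u-f_u)^2+v_u\big)(\omega_u)\big]\geq0.$$
Proposition \ref{prop:evol} therefore reads
\begin{equation}\label{eq:step}
U_N(t_1)=U_N(u)-\delta(u)+\int_u^{t_1}\cB_{u'}(\Phi_{u'})\,du'.
\end{equation}
The integrand is bounded in absolute value by a constant $C_0$. Hence $V(u)=U_N(u)-C_0u$ is nonincreasing, which gives measurability, and $\delta(u)\leq V(t_0)-V(t_1)$.

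Let $\Phi^*=2\sigma f_u-f_u^2$. Then $\|(\Phi_u-\Phi^*)(\omega_u)\|_{L^2}\leq5\sqrt{\delta(u)}$. By \eqref{eq:mecke},
$$\cB_u(\Phi_u)=\E[w'\Phi_u(\omega_u)]+\frac N2\E\sum_{z\in\eta}\gamma(z)\Phi_u(\omega_u+\delta_z),$$
where $w'=w+\frac{N^2}2X_u(\gamma)-N\eta(\gamma)$ is bounded in $L^2$. In the first term, we may thus replace $\Phi_u$ by $\Phi^*$ at a cost $C\sqrt{\delta(u)}$. For the second, let $c_z=g_u(\omega_u+\delta_z)-f_u(\omega_u)$. Using $v_u\geq0$ and then $\E[\xi|\omega_u]=0$, we get
\begin{align*}
\E\sum_{z\in\eta}\gamma(z)\big(\Phi_u(\omega_u+\delta_z)-\Phi^*(\omega_u)\big)&\leq\E\sum_{z\in\eta}\gamma(z)(2\xi c_z-c_z^2)\\
&=\E\sum_{z\in\eta}\big(2(\gamma-\hat\gamma)(z)\,\xi c_z-\gamma(z)c_z^2\big)\\
&\leq\gamma_-^{-1}\,\E[|\eta|\,\Gamma^2\xi^2].
\end{align*}
It follows that $\cB_u(\Phi_u)\leq S_N(u)+C\sqrt{\delta(u)}$. By \eqref{eq:step},
$$U_N(t_1)-U_N(t_0)\leq\int_{t_0}^{t_1}\bar S(u)\,du+C(t_1-t_0)\big(V(t_0)-V(t_1)\big)^{1/2}.$$
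Sum this over a partition of $[0,t]$ into $n$ equal intervals. The last terms add up to at most $Ctn^{-1/2}(V(0)-V(t))^{1/2}$, which tends to $0$. Finally $U_N(0)=0$, since $\sigma$ and $X_0$ are independent.
\end{proof}

\begin{thm}\label{thm:uniq}
Under {\rm(H1)}, {\rm(H2)} and {\rm(H3$'$)}, two solutions with the same light-tailed initial law have the same law.
\end{thm}

\begin{proof}
Since $q<3/2$, Propositions \ref{prop:scale}, \ref{prop:main} and \ref{prop:growth} give
$$U_N(t)\leq\int_0^t\Big(-\frac{\gamma_-}6N^2U_N'(u)+CN^{1-\kappa}R_N(u)+\frac CN\Big)du.$$
The integrand is jointly measurable, because $U_N(u)$ is measurable in $u$ and continuous in $N$. Integrate against $N^{-2}dN$ over $[N_0,\infty)$. As $U_N$ is nondecreasing in $N$ and $\int_{N_0}^\infty U_N'\,dN=R_{N_0}$, we obtain
$$\frac{U_{N_0}(t)}{N_0}\leq\Big(-\frac{\gamma_-}6+\frac C{\kappa N_0^\kappa}\Big)\int_0^tR_{N_0}(u)\,du+\frac{Ct}{N_0^2}.$$
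For large $N_0$ the bracket is negative, so $U_{N_0}(t)\leq Ct/N_0$. Letting $N_0\to\infty$ yields $\E[\sigma|X_t]=0$. This means that $X_t^+$ and $X_t^-$ have the same law.

We pass to finite-dimensional laws as in \cite[Theorem 4.4.2]{EK}. Suppose that they agree at times $t_1<\dots<t_n$. Weight both solutions by the same bounded probability density, depending on the values at these times, and shift time by $t_n$. We obtain two solutions with the same initial law, which is light-tailed by \eqref{eq:mom}. Their marginals agree, so the original laws agree at any times $t_1<\dots<t_n<t_{n+1}$.
\end{proof}

\section{Extension to locally equicontinuous rates}

The modulus of continuity of $p*\mu$ grows with $|\mu|$, so the rates of Corollary \ref{cor:main} need not satisfy (H3$'$). The passage to (H3) uses standard compactness and localization arguments.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:main}.} For existence, let $X^n$ evolve on each interval $[j/n,(j+1)/n]$ as a super-Brownian motion with the bounded continuous rate $\gamma(X^n_{j/n},\cdot)$; such processes are constructed in \cite[Chapter II]{Per02}. The proof of \eqref{eq:mom} uses only the bound $\gamma_+$, so it applies uniformly in $n$. The sets $\{\mu:\mu(\la\cdot\ra)\leq K\}$ are compact, and $X^n(\varphi)$ is tight for $\varphi\in C_b^2$ by Kolmogorov's criterion. Hence $(X^n)$ is tight, by Jakubowski's criterion \cite[Theorem II.4.1]{Per02}. Weak convergence implies convergence for $\cW$, so $\mu\mapsto\gamma(\mu,\cdot)$ is continuous for the uniform norm by (H2). Every limit point therefore satisfies \eqref{eq:MP}.

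For uniqueness, let
$$\gamma_K(\mu,x)=\gamma\big(\min(1,K/|\mu|)\,\mu,\,x\big).$$
The distance $\cW$ comes from a norm that equals $|\mu|$ on $\cM$, and the radial retraction onto a ball is $2$-Lipschitz in any normed space. So $\gamma_K$ satisfies (H1), (H2) and (H3$'$).

Let $X$ be a solution for $\gamma$, and $\tau=T\wedge\inf\{t:|X_t|\geq K\}$. By \eqref{eq:mom}, $X_\tau$ is light-tailed, so there is a solution for $\gamma_K$ whose initial law is that of $X_\tau$. Continue $X$ after $\tau$ with the conditional law of this solution given its starting point. As in \cite[Lemma 4.5.16]{EK}, the result is a solution for $\gamma_K$. By Theorem \ref{thm:uniq}, the law of $X_{\cdot\wedge\tau}$ is determined by that of $X_0$. It remains to let $K\to\infty$ and then $T\to\infty$. \qed

\section{The remaining proofs}\label{sec:proofs}

\noindent{\bf Proof of Proposition \ref{prop:H}.} We have $\chi*g\geq\gamma_-$, and the derivatives of $\chi*g$ up to order $s$ are bounded independently of $g$. Expand $(\varphi,(\chi*g)\varphi)$ by Leibniz's rule. The terms in which no derivative falls on $\chi*g$ add up to at least $\gamma_-\|\varphi\|^2$. Every other term has a spare factor $r$, and is at most $Cr\|\varphi\|^2$ in absolute value, with $C$ independent of $r$. This gives \eqref{eq:garding} for small $r$.

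By \eqref{eq:sob}, the map $z\mapsto k_z$ has norm and Lipschitz constant at most $C\la n\ra^{d+1}$ on the unit cube centered at $n\in\mathbb Z^d$. By Kolmogorov's criterion, $W(k_z)$ has a continuous version whose supremum over this cube has $L^p$ norm at most $C_p\la n\ra^{d+1}$. Since $\sum_n\la n\ra^{-d-1}<\infty$, the second term of $Z_W$ has all its moments.

For the first term, realize $W$ as
$$W(\varphi)=\sum_{|\beta|\leq s}r^{|\beta|}W_\beta\big(\la\cdot\ra^{-d-1}\partial^\beta\varphi\big),$$
with independent white noises $W_\beta$ on $\R^d$. Take $\vartheta\in C_c^\infty((-1,1)^d)$ with $\sum_n\vartheta(\cdot-n)=1$. Let $(e_{n,l})_{l\in\mathbb Z^d}$ be the Fourier basis of $L^2(n+(-1,1)^d)$, and let $j=\lfloor d/2\rfloor+1$, so that $s+j\leq d+4$. For $\varphi\in\mathcal C$, the function $\vartheta(\cdot-n)\la\cdot\ra^{-d-1}\partial^\beta\varphi$ has Sobolev norm of order $j$ at most $C\la n\ra^{-d-1}$. By the Cauchy--Schwarz inequality,
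$$\sup_{\varphi\in\mathcal C}|W(\varphi)|\leq C\sum_{\beta,n}\la n\ra^{-d-1}\Big(\sum_l\la l\ra^{-2j}|W_\beta(e_{n,l})|^2\Big)^{1/2}.$$
The right side has all its moments because $2j>d$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop:scale}.} We first let $N$ and $\lambda$ vary independently. Given $X$, take a Poisson process on $\R^d\times(0,\infty)$ with intensity $X(dz)\,dv$, and let $\eta_N$ consist of the positions of its atoms with $v\leq N$. Let $B$ be an independent cylindrical Brownian motion on $\cH$, and $\zeta_\lambda=k_X+B_\lambda/\lambda$. The $\sigma$-fields $\cG_{N,\lambda}$ generated by $(\eta_v)_{v\leq N}$ and $(\zeta_v)_{v\leq\lambda}$ increase in both indices. Given $(\eta_N,\zeta_\lambda)$, the marks $v$ and the bridge of $B$ over $[0,\lambda]$ are independent of $X$. Hence $\E[\rho|\cG_{N,\lambda}]=\E[\rho|\eta_N,\zeta_\lambda]$.

Denote the second moment of this variable by $U(N,\lambda)$. Then $U_N=U(N,N^q)$ is nondecreasing. It tends to $U_\infty$ by martingale convergence, since $\eta_N/N\to X$ almost surely.

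Increase $N$ to $N+h$. The observation gains a Poisson process $\eta'$ with intensity $hX$, and $f$ changes by some $g(\omega,\eta')$ with $|g|\leq2$. Write $g_\emptyset=g(\omega,0)$ and $g_z=g(\omega,\delta_z)$. Distinguishing the values of $|\eta'|$,
\begin{multline*}
U(N+h,\lambda)-U(N,\lambda)=\E[2\xi g-g^2]\\
\leq\E\big[e^{-h|X|}(2\xi g_\emptyset-g_\emptyset^2)\big]+h\,\E\int(2\xi g_z-g_z^2)X(dz)+Ch^2.
\end{multline*}
Since $\E[\xi g_\emptyset]=0$, the first term is at most $\E[-g_\emptyset^2+6h|X||g_\emptyset|]\leq Ch^2$. In the second, \eqref{eq:ibpP} allows us to replace $\xi$ by $D_zf$. Therefore
\begin{equation}\label{eq:dN}
U(N+h,\lambda)-U(N,\lambda)\leq h\,\E X\big((Df)^2\big)+Ch^2.
\end{equation}

For the other variable we have
\begin{equation}\label{eq:dl}
U(N,\lambda')-U(N,\lambda)=\int_\lambda^{\lambda'}\E\big\|\Cov(\rho,k_X|\cG_{N,v})\big\|^2dv.
\end{equation}
Indeed, suppose that only finitely many coordinates of $vk_X+B_v$ are observed. The filtering equation \cite{FKK} then says that the conditional mean of $\rho$ has differential $c_v\cdot dI_v$. Here $I$ is a Brownian motion, and $c_v$ is the conditional covariance of $\rho$ with these coordinates of $k_X$. It\^o's isometry gives the corresponding version of \eqref{eq:dl}. We let the number of coordinates tend to infinity, using martingale convergence and $\E\|k_X\|^2<\infty$.

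By \eqref{eq:dN} and \eqref{eq:dl}, $U$ is locally Lipschitz. This is true for every function $\rho$ of $X$ bounded by $1$. By density, $\E[F(X)|\cG_{N,\lambda}]$ is thus $L^2$-continuous in $(N,\lambda)$ for every square integrable $F(X)$, real or $\cH$-valued. So the integrand in \eqref{eq:dl} is continuous in $(N,v)$. At $(N,\lambda)$ it equals $\lambda^{-2}\E\|\psi\|^2$. Taking $\lambda=N^q$, we conclude that
$$U_N'\leq\E X\big((Df)^2\big)+qN^{q-1}\lambda^{-2}\,\E\|\psi\|^2=N^{-2}(\cE_1+q\,\cE_2).\eqno\qed$$

\medskip
\noindent{\bf Proof of Proposition \ref{prop:main}.} By \eqref{eq:q} and $\alpha>2/3$,
$$\theta=\max\{2-q\alpha,\ q(1-\alpha/2),\ 2q-2\}<1.$$
We write $A\preceq A'$ if $A\leq A'+N^\theta\,\E[Z\bar\xi^2]$. Let $\epsilon=\gamma_-/16$ and $\cE_3=\E X(\psi^2)<\infty$.

In \eqref{eq:S} we may replace $2\sigma f-f^2$ by $\Phi=2\rho f-f^2$. By Proposition \ref{prop:deriv},
$$\partial_g\Phi=2\xi\,(\psi,g),\qquad\partial^2_{k_z}\Phi=2\xi H(z)-2\psi(z)^2.$$
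These derivatives have all their moments, so we can integrate by parts in $W$, given $(X,\eta)$. This yields
$$\E[w\Phi]=\E[\xi X(\gamma H)]-\E X(\gamma\psi^2)+2\E[\xi(\psi,a)]+2\E[\xi(\psi,b)].$$
With $D_z^-=f(\omega)-f(\omega-\delta_z)$, we also have $\Phi(\omega-\delta_z)-\Phi(\omega)=-2\xi D_z^--(D_z^-)^2$. Hence $S_N=A_1+A_2+A_3+A_4$, where
\begin{gather*}
A_1=-\frac N2\E\sum_{z\in\eta}\gamma(z)\big(2\xi D_z^-+(D_z^-)^2\big)+\frac N{2\gamma_-}\E[|\eta|\,\Gamma^2\xi^2],\\
A_2=\E[\xi X(\gamma H)]-\E X(\gamma\psi^2),\qquad A_3=2\E[\xi(\psi,a)],\qquad A_4=2\E[\xi(\psi,b)].
\end{gather*}

\emph{Births and deaths.} By \eqref{eq:mecke}, $N\E\sum_{z\in\eta}(D_z^-)^2=\cE_1$. Also $\E[\xi\sum_{z\in\eta}\hat\gamma(z)D_z^-]=0$, because the sum is a function of $\omega$. By Young's inequality,
\begin{align*}
A_1&\leq-\frac{\gamma_-}2\cE_1+N\,\E\sum_{z\in\eta}\Gamma|\xi||D_z^-|+\frac N{2\gamma_-}\E[|\eta|\,\Gamma^2\xi^2]\\
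&\leq-\Big(\frac{\gamma_-}2-\epsilon\Big)\cE_1+CN\,\E[|\eta|\,\Gamma^2\xi^2].
\end{align*}
By \eqref{eq:bounds}, $N|\eta|\Gamma^2\leq N^{2-q\alpha}Z$. Thus
\begin{equation}\label{eq:A1}
A_1\preceq-(\gamma_-/2-\epsilon)\,\cE_1.
\end{equation}

\emph{The Hessian term.} We subtract $\hat\gamma$ from $\gamma$. By \eqref{eq:bounds},
$$\E[\xi X((\gamma-\hat\gamma)H)]\leq\lambda^{1-\alpha/2}\,\E[Z\bar\xi^2].$$
By \eqref{eq:ibpP}, Young's inequality and \eqref{eq:bounds},
$$\E[\xi X(\hat\gamma H)]=\E X(\hat\gamma H\,Df)\leq\epsilon\,\cE_1+CN^{-2}\E X(H^2)\leq\epsilon\,\cE_1+N^{2q-2}\E[Z\bar\xi^2].$$
Therefore
\begin{equation}\label{eq:A2}
A_2\preceq\epsilon\,\cE_1-\gamma_-\cE_3.
\end{equation}

\emph{The cross term.} This is the term that produces $\cE_2$. Let
$$\tilde a=\int(\gamma-\hat\gamma)(z)\,k_z\,(\eta-NX)(dz).$$
Then $(\psi,a)=(\psi,\tilde a)+\eta(\hat\gamma\psi)-NX(\hat\gamma\psi)$. The middle term is a function of $\omega$, so
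$$A_3=2\E[\xi(\psi,\tilde a)]-2N\,\E[\xi X(\hat\gamma\psi)].$$
Given $(X,W)$, the function $\gamma-\hat\gamma$ is fixed and $\eta$ is still a Poisson process. This is why $\hat\gamma$ was defined from $\zeta$ alone. Rosenthal's inequality for Hilbert-valued Poisson integrals gives, for $p\geq2$,
$$\E\big[\|\tilde a\|^p\,\big|\,X,W\big]\leq C_p\,\Gamma^p\Big[\Big(N\int\|k_z\|^2X(dz)\Big)^{p/2}+N\int\|k_z\|^pX(dz)\Big].$$
Hence $\|\tilde a\|\leq N^{1/2}\lambda^{-\alpha/2}Z$, and
$$2\E[\xi(\psi,\tilde a)]\leq\epsilon\,\cE_2+\lambda^{1-\alpha}\E[Z\xi^2]\preceq\epsilon\,\cE_2.$$
Next, let $\gamma^\sharp=\chi*\hat\gamma$. Averaging \eqref{eq:moll} gives $|\hat\gamma-\gamma^\sharp|\leq\gamma_-/8$. Apply \eqref{eq:ibpG} to $\gamma^\sharp\psi$ and \eqref{eq:ibpP} to $(\hat\gamma-\gamma^\sharp)\psi$, and then use \eqref{eq:garding}:
\begin{align*}
-2N\,\E[\xi X(\hat\gamma\psi)]&=-\frac{2N}\lambda\E(\psi,\gamma^\sharp\psi)-2N\,\E X\big((\hat\gamma-\gamma^\sharp)\,\psi\,Df\big)\\
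&\leq-\gamma_-\cE_2+\frac{\gamma_-}8(\cE_1+\cE_3).
\end{align*}
We obtain
\begin{equation}\label{eq:A3}
A_3\preceq-(\gamma_--\epsilon)\,\cE_2+\frac{\gamma_-}8(\cE_1+\cE_3).
\end{equation}

\emph{The motion term.} Since $\|b\|\leq Z$ and $q-1\leq\theta$,
\begin{equation}\label{eq:A4}
A_4\leq\epsilon\,\cE_2+\frac\lambda N\,\E[Z\xi^2]\preceq\epsilon\,\cE_2.
\end{equation}

Adding \eqref{eq:A1}--\eqref{eq:A4}, and dropping a negative multiple of $\cE_3$, we find
$$S_N\leq-\frac{\gamma_-}4(\cE_1+\cE_2)+N^\theta\,\E[Z\bar\xi^2].$$
Let $\kappa=(1-\theta)/2$. We have $\bar\xi^2\leq8$ and $\E\bar\xi^2=2R_N$, so H\"older's inequality gives $\E[Z\bar\xi^2]\leq CR_N^{1-\kappa/2}$. If $R_N\geq N^{-2}$, then $N^\theta R_N^{1-\kappa/2}\leq N^{1-\kappa}R_N$. Otherwise $N^\theta R_N^{1-\kappa/2}\leq N^{-1}$. The proposition follows. \qed

\end{document}
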